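\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathbb V}
\newcommand{\vac}{\mathbf 1}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\oG}{\overline G}

\begin{document}

\title[$N=4$ vertex algebras and Coxeter groups]{A realization of simple $N=4$ vertex algebras for all finite Coxeter groups}
\author{Claude}
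\date{Autonomous unpublished manuscript}
\keywords{vertex superalgebras, $N=4$ superconformal algebra, screening operators, Coxeter groups, associated varieties}

\begin{abstract}
Let $\Gamma$ be a finite Coxeter group of rank $r$ with degrees $d_1,\dots,d_r$. We realize a vertex superalgebra $\W_\Gamma$ as a kernel of screening operators in $r$ copies of the $\beta\gamma bc$ system. It is a conformal extension of a small $N=4$ superconformal vertex algebra with $c=-3\sum(2d_i-1)$, and for $\Gamma=\Z_2$ it is Adamovi\'c's algebra with $c=-9$. We prove that $\W_\Gamma$ is simple, finitely strongly generated and quasi-lisse. Its associated variety is $(\h\oplus\h^*)/\Gamma$; for type $H_4$ we prove this only up to a bijective normalization. For the Weyl group of any simple Lie algebra $\g$ we identify $\W_\Gamma$ with the BRST chiral algebra of $N=4$ Yang--Mills theory. This proves the Higgs branch conjecture for these theories, and shows that the chiral algebras for $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$ are isomorphic.
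\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct a simple vertex superalgebra with small $N=4$ supersymmetry for every finite Coxeter group, and use the construction to study the chiral algebras of $N=4$ Yang--Mills theory.

Our starting point is a theorem of Adamovi\'c \cite[Theorem 6.1, Corollary 6.2]{A}. It describes the simple $N=4$ vertex algebra with $c=-9$ inside one $\beta\gamma bc$ system in three ways: by generators, as the maximal $sl_2$--integrable submodule, and as the kernel of a screening operator. Bonetti, Meneghelli and Rastelli \cite{BMR} conjectured that this is the case $\Gamma=\Z_2$ of a family of simple, finitely strongly generated vertex algebras labelled by reflection groups, with associated varieties
$$\M_\Gamma=(\h\oplus\h^*)/\Gamma .$$
They constructed a number of examples of rank at most three. For the Weyl group of $\g$ they also conjectured that one obtains the BRST algebra $\V(\g)$ attached to $N=4$ Yang--Mills theory in \cite{BL}.

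In arbitrary rank the strongest results concern type $A$. Arakawa, Kuwabara and M\"oller \cite{AKM} used Hilbert schemes to construct a vertex algebra with associated variety $\M_{S_n}$ and a free-field realization; they left its simplicity open. He \cite{He} proved that $\V(\mathfrak{sl}_n)$ is strongly generated by its Casimir multiplets. For general $\g$, simplicity of $\V(\g)$ follows from the work of Beem and Garner \cite{BG}. Huang, Ren and Wang \cite{HRW} proved that the flavored Schur indices for $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$ agree. Arakawa, Dai and Song \cite{ADS} proved the Higgs branch conjecture of \cite{BR} for several families of gauge theories. They assume that the gauge group acts freely on an open set, which excludes the adjoint representation.

We shall define $\W_\Gamma$ for every finite Coxeter group, crystallographic or not, as a kernel of screening operators in the chiral de Rham complex of $\h/\Gamma$. It contains an $N=4$ structure given by explicit formulas (Theorem \ref{N4}). It is simple, and all three descriptions from \cite{A} remain valid (Theorem \ref{simple}). It is finitely strongly generated (Theorem \ref{finite}). For Weyl groups $\V(\g)\cong\W_\Gamma$ (Theorem \ref{YM}). Finally, $\W_\Gamma$ is quasi-lisse, and its associated variety is $\M_\Gamma$ if $\Gamma$ has no factor of type $H_4$ (Theorem \ref{variety}). For $H_4$ we prove that $\M_\Gamma$ is the normalization of the associated variety, and that the normalization map is bijective. We do not treat non-real reflection groups.

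The result of \cite{A} enters as the local model along a reflection hyperplane. The use of symplectic fermions at a generic point follows the physical picture of \cite{BeMR}. Our filtration is modelled on the $R$--filtration of \cite{BMR}. Two gradings exchanged by a Fourier transform, combined with localization, are also used in \cite{ADS}.

\section{Preliminaries}

In this section we fix notation for vertex superalgebras, the chiral de Rham complex and reflection groups.

We write $\partial$ for the translation operator, and we do not require parity to be determined by conformal weight. We shall use the commutator formula and the following case of the Borcherds identity:
\begin{equation}\label{borch}
\sum_{j\ge0}\binom pj(a_{(j-1)}b)_{(p+q-j)}=\sum_{j\ge0}\bigl(a_{(p-1-j)}b_{(q+j)}\pm b_{(q-1-j)}a_{(p+j)}\bigr).
\end{equation}
Let $C_2(V)$ be the span of the vectors $a_{(-2)}b$, and let $R_V=V/C_2(V)$. A non-negatively graded $V$ is finitely strongly generated if and only if the Poisson superalgebra $R_V$ is finitely generated \cite{Li2}. The associated variety $X_V$ is the reduced spectrum of $R_V$. One calls $V$ quasi-lisse if $X_V$ has finitely many symplectic leaves \cite{AK}.

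Suppose that $V$ is conformal and $\frac12\Z_{\ge0}$--graded, with $V_0=\C\vac$ and $L_1V_1=0$. Then $V$ has an invariant bilinear form with $(\vac,\vac)=1$, whose radical is the maximal ideal (\cite{Li1}; see \cite[Section 2.1]{BG} for this generality). Up to a non-zero factor, the adjoint of $a_{(n)}$ is
\begin{equation}\label{adj}
\sum_{j\ge0}\tfrac1{j!}(L_1^ja)_{(2\wt a-n-j-2)} .
\end{equation}

Let $U$ be a smooth affine variety with \'etale coordinates $t_1,\dots,t_r$. The chiral de Rham complex $\Omega(U)$ of \cite{MSV} is generated by $\OO(U)$, even fields $p_i$ and odd fields $dt_i,c_i$, with non-zero brackets
$$[p_i{}_\lambda g]=\partial g/\partial t_i,\qquad [c_i{}_\lambda dt_j]=\delta_{ij}.$$
As a vector space it is the tensor product of $\OO(U)$ and the polynomial superalgebra in the \emph{letters} $\partial^{j+1}t_i$, $\partial^jp_i$, $\partial^jdt_i$, $\partial^jc_i$, $j\ge0$. The \emph{fermion number} is $1$ on $dt_i$ and $-1$ on $c_i$. Put $Q=\sum p_i\,dt_i$ and $d=Q_{(0)}$, so that $dc_i=p_i$.

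By \cite[Sections 3, 4]{MSV}, the algebra $\Omega(U)$ and the derivation $d$ do not depend on the coordinates. Functions and forms transform as usual, and the $c_i$ transform as the vector fields $\partial/\partial t_i$. In new coordinates $t'$ the vector $Q$ is replaced by
\begin{equation}\label{anomaly}
Q'=Q-\partial\bigl(d\log\det(\partial t'/\partial t)\bigr).
\end{equation}
Dominant \'etale maps induce embeddings of these algebras. The same statements hold for formal coordinates.

Let $\Gamma$ be a finite real reflection group acting on the complexified space $\h$, with $\dim\h=r$ and $\h^\Gamma=0$. Choose orthonormal coordinates $x_1,\dots,x_r$ and basic invariants $u_1,\dots,u_r$ of degrees $d_i\ge2$, and put $B=\h/\Gamma$. Let $\delta$ be the product of the positive roots, $\h^\circ=\{\delta\ne0\}$, and
$$N=\deg\delta=\sum(d_i-1),\qquad c_\Gamma=-3(r+2N)=-3\sum(2d_i-1).$$
We shall use the following classical facts (\cite{So}, \cite{St}).
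\begin{enumerate}
\item[(R1)] $\det(\partial u/\partial x)$ is a non-zero multiple of $\delta$, and stabilizers of points of $\h$ are generated by reflections.
\item[(R2)] Invariant polynomial differential forms on $\h$ are generated by the $u_i$ and $du_i$. In particular $(\Lambda^k\h^*)^\Gamma=0$ for $k>0$.
\item[(R3)] A polynomial annihilated by all $u_i(\partial/\partial x)$ has degree at most $N$.
\end{enumerate}

In the coordinates $u_i$, the algebra $\Omega(B)$ is the tensor product of $r$ copies of the $\beta\gamma bc$ system. We denote its generators by $u_i,p_i,du_i,c_i$. It is contained in the $\Gamma$--invariant part of $\Omega^\circ=\Omega(\h^\circ)$. We denote the generators of $\Omega^\circ$ in the coordinates $x_\mu$ by $x_\mu,y_\mu,\psi_\mu=dx_\mu,\chi_\mu$, and put $\theta_\mu=\partial\chi_\mu$. A dot means a sum over $\mu$ of normally ordered products.

The algebra $\Omega^\circ$ has a bigrading $(w_+,w_-)$:
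$$x:(1,0),\qquad y:(0,1),\qquad\psi,\theta:(1,1),\qquad\chi:(0,0).$$
The bidegree of $a_{(n)}b$ is the sum of those of $a$ and $b$, minus $(n+1,n+1)$. The grading $w_-$ is non-negative and independent of coordinates. We put $\wt=\frac12(w_++w_-)$.

Let $F_m$ be the span of the products of a homogeneous function $g$ and $k$ letters in the coordinates $x_\mu$, with $\deg g+k\le m$. This filtration is finite in each bidegree. By Wick's theorem $(F_m)_{(n)}F_{m'}$ lies in $F_{m+m'}$, and in $F_{m+m'-2}$ if $n\ge0$. So the associated graded is a Poisson vertex algebra, namely the polynomial superalgebra in the letters over $\OO(\h^\circ)$. We write $\sigma(a)$ for the symbol of $a$. We call it \emph{polynomial} if its coefficients lie in $\C[\h]$.

\section{A realization of the $N=4$ superconformal algebra with central charge $c_\Gamma$}

In this section we shall define $\W_\Gamma$ and exhibit its $N=4$ structure.

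Our screening operators are the odd derivations $\psi_{\mu(0)}=\operatorname{Res}_zY(dx_\mu,z)$ of $\Omega^\circ$. Their common kernel $\F$ is generated by $\OO(\h^\circ)$ and the fields $y_\mu,\psi_\mu,\theta_\mu$. For an orthogonal vector space $E$, let $\F(E)\subset\Omega(E)$ be the analogous algebra with polynomial functions. It is a tensor product of $\beta\gamma$ systems and symplectic fermions.

\begin{definition}
$\W=\W_\Gamma=\Omega(B)\cap\F=\bigcap_\mu\Ker_{\Omega(B)}\psi_{\mu(0)}$.
\end{definition}

Clearly $\W$ is bigraded, its part with $w_-=0$ is $\C[B]$, and $\W_{\Gamma_1\times\Gamma_2}=\W_{\Gamma_1}\otimes\W_{\Gamma_2}$. For $\Gamma=\Z_2$ the screening current $dx$ is a multiple of $u^{-1/2}du$, so $\psi_{(0)}$ is a multiple of the operator $\widetilde Q$ of \cite{A}. By \cite[Corollary 6.2]{A}, $\W_{\Z_2}$ is the simple $N=4$ vertex algebra with $c=-9$, and $\wt$ is its conformal grading. We only need the consequence that its weight spaces are finite-dimensional.

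For $b\in\h$ let $\Gamma'$ be its stabilizer and $\delta'$ the product of the positive roots of $\Gamma'$. Put
$$E=\h^{\Gamma'},\qquad B'=\h/\Gamma',\qquad\rho=(\delta/\delta')^2,\qquad U_b=\{\rho\ne0\}\subset B'.$$
Then $U_b$ contains the image of $b$ and is \'etale over $B$. Write $\W(Z)=\Omega(Z)\cap\F$ for $Z=B,B',U_b$. Thus
\begin{equation}\label{slice}
\W\subset\W(U_b)\supset\W(B')=\W_{\Gamma'}\otimes\F(E),
\end{equation}
where $\Gamma'$ is regarded as acting on $E^\perp$.

\begin{lemma}\label{base}
For $Z=B$ or $B'$ and $U=U_b$ we have $R_{\W(U)}=\OO(U)\otimes_{\OO(Z)}R_{\W(Z)}$.
\end{lemma}

\begin{proof}
Use the basic invariants $t_i$ of $Z$ as \'etale coordinates on $U$ and $\h^\circ$. Write $g*v$ for multiplication by a function $g$ in the resulting tensor decomposition, so that $t_i*v=t_{i(-1)}v$. The screening operators are linear for $*$. The operators $\sum_\mu(\partial t_i/\partial x_\mu)*\psi_{\mu(0)}$ have the same common kernel by (R1), and they are invariant, so they are defined over the image of $\h^\circ$ in $Z$. Flat base change gives $\W(U)=\OO(U)\otimes_{\OO(Z)}\W(Z)$. Put $C=\OO(U)\otimes_{\OO(Z)} C_2(\W(Z))$. We must show that $C=C_2(\W(U))$.

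By Taylor's formula, $g_{(n)}$ is a sum of operators $g'*t_{i_1(n_1)}\cdots t_{i_k(n_k)}$, where $g'$ is a multiple of a $k$-th derivative of $g$, all $n_j\ne-1$, and $\sum(n_j+1)=n+1$. Hence $g_{(-1)}v-g*v$ and the vectors $g_{(n)}v$, $n\le-2$, lie in
$$\sum_{i,\ m\ge2}t_{i(-m)}\W(U)\subset C\cap C_2(\W(U)).$$
It follows that $g_{(-1)}C\subset C\subset C_2(\W(U))$. Moreover, $g_{(-1)}-g*$ lowers the degree in the letters dual to the $t_i$. So the vectors $g_{(-1)}a$, $a\in\W(Z)$, span $\W(U)$.

We now prove $a_{(-m)}\W(U)\subset C$ for $m\ge2$, by induction on $w_-(a)$. For $a,v\in\W(Z)$ we have
$$a_{(-m)}g_{(-1)}v=g_{(-1)}a_{(-m)}v-\sum_{j\ge0}(-1)^j(g_{(j)}a)_{(-m-1-j)}v\in C,$$
since $w_-(g_{(j)}a)<w_-(a)$. Then for $a\in\W(Z)$ and $v\in\W(U)$,
$$(g_{(-1)}a)_{(-m)}v=\sum_{j\ge0}\bigl(g_{(-1-j)}a_{(-m+j)}v+a_{(-m-1-j)}g_{(j)}v\bigr)\in C.\qedhere$$
\end{proof}

Put $\ell_\mu=\partial\log\delta/\partial x_\mu$ and $\omega=d\log\delta=\ell\cdot\psi$. By (\ref{anomaly}),
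$$Q_B:=\sum p_i\,du_i=y\cdot\psi-\partial\omega .$$
Define
\begin{gather*}
e=\tfrac12\,x\cdot x,\qquad f=-\tfrac12\,y\cdot y+d(\ell\cdot\theta),\qquad h=e_{(0)}f=x\cdot y-\partial\log\delta,\\
G^+=x\cdot\psi,\qquad G^-=-Q_B,\qquad\oG^+=x\cdot\theta,\qquad\oG^-=-f_{(0)}\oG^+,\\
L=G^-_{(0)}\oG^++\tfrac12\partial h=\theta\cdot\psi+\tfrac12(\partial x\cdot y-x\cdot\partial y)-\tfrac12\partial^2\log\delta .
\end{gather*}
Here $d(\ell\cdot\theta)=\ell\cdot\partial y+d\ell\cdot\theta$. The terms with $\log\delta$ do not contribute to $h_{(0)}$, $L_{(0)}$ or $L_{(1)}$. So on $\Omega^\circ$ these operators are $w_+-w_-$, $\partial$ and $\wt$.

\begin{lemma}
These eight vectors belong to $\W$.
\end{lemma}

\begin{proof}
They lie in $\F$. It suffices to show that $\oG^+$ and $f$ lie in $\Omega(B)$, since $e$, $G^+=de$ and $Q_B$ do. We have $\chi_\mu=\sum_i(\partial u_i/\partial x_\mu)c_i$, and therefore
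$$\oG^+=\sum_i\bigl(d_iu_i\,\partial c_i+(d_i-1)\,\partial u_i\,c_i\bigr)\in\Omega(B).$$
The functions $\nabla u_i\cdot\nabla u_j$ and the forms $\nabla u_i\cdot d\nabla u_j$ are invariant and polynomial. By (R2) they are regular on $B$, and hence $\chi\cdot\theta\in\Omega(B)$. The derivative of $u_i$ along a root $\alpha$ is divisible by $\alpha$, so $\ell\cdot\nabla u_i\in\C[B]$. Thus $\ell\cdot\chi\in\Omega(B)$. Now $Q_{B(1)}=(y\cdot\psi)_{(1)}+\omega_{(0)}$, which gives
$$Q_{B(1)}(\chi\cdot\theta)=-\chi\cdot y+\ell\cdot\theta-\partial\ell\cdot\chi .$$
Adding $\partial(\ell\cdot\chi)$ we get $-\chi\cdot y+2\,\ell\cdot\theta\in\Omega(B)$. Its image under $d$ is $2f$.
\end{proof}

\begin{lemma}\label{pole}
Let $f'\in F_2$ have symbol $-\frac12y\cdot y$. If $v\in\Omega^\circ$ is annihilated by a power of $f'_{(0)}$, then $\sigma(v)$ is polynomial.
\end{lemma}

\begin{proof}
On symbols, $f'_{(0)}$ induces the derivation $\partial^jx_\mu\mapsto-\partial^jy_\mu$. It sends a root $\alpha(x)$ to $-\alpha(y)$, which is not a zero divisor modulo $\alpha(x)$. So it raises the order of any pole along $\alpha(x)=0$ by exactly one.
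\end{proof}

\begin{proposition}\label{poly}
Every element of $\W$ has a $\Gamma$--invariant polynomial symbol. In particular $w_\pm\ge0$ on $\W$, the weight spaces of $\W$ are finite-dimensional, and $\W_0=\W\cap F_1=\C\vac$.
\end{proposition}

\begin{proof}
Let $b$ be a generic point of the hyperplane $\alpha=0$, so that $\Gamma'=\Z_2$. Let $f'\in\W(B')$ be the vector $f$ formed with $\delta'$ in place of $\delta$. By (\ref{slice}) and \cite{A}, the weight spaces of $\W(B')$ are finite-dimensional. The operator $f'_{(0)}$ preserves them and lowers $w_+$, so it is locally nilpotent.

Let $a\in\W\subset\W(U_b)$. On $\Omega(U_b)$ the operators $\rho_{(-1)}$ and $\rho*$ commute, and their difference is locally nilpotent. Hence $\rho_{(-1)}^Ka\in\W(B')$ for large $K$. By Lemma \ref{pole} its symbol $\rho^K\sigma(a)$ is polynomial. So $\sigma(a)$ has no pole along $\alpha=0$. The remaining claims follow because all generators of the symbol algebra of $\F$ have positive weight, and $\Gamma$ has no linear invariants.
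\end{proof}

\begin{theorem}\label{N4}
The vectors $J^+=e$, $J^0=h$, $J^-=f$, $G^\pm$, $\oG^\pm$, $L$ satisfy the relations of the small $N=4$ superconformal algebra \cite[Section 5]{A} with central charge $c_\Gamma$, and $L$ is a conformal vector of $\W$.
\end{theorem}

\begin{proof}
These vectors lie in $F_2$. Their symbols are the quadratic expressions obtained by omitting the terms with $\delta$; in particular $\sigma(\oG^-)=y\cdot\theta$. Single contractions show that the symbols satisfy the $N=4$ relations with $c=0$. So the relations hold in $\W$ modulo $\W\cap F_1=\C\vac$. The constant terms define pairings which are invariant under $sl_2=\langle e_{(0)},h_{(0)},f_{(0)}\rangle$ and preserve the fermion number. They are therefore determined by three numbers. Using $x\cdot\ell=N$ we find
$$e_{(1)}f=-\tfrac r2-N,\qquad G^-_{(2)}\oG^+=-r-2N,\qquad L_{(3)}L=-\tfrac{3r}2-3N .$$
These are $c_\Gamma/6$, $c_\Gamma/3$ and $c_\Gamma/2$, as required.
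\end{proof}

By Proposition \ref{poly}, $\W$ is an integrable $sl_2$--module. Put
$$\bar u_i=\frac{(-1)^{d_i}}{d_i!}f_{(0)}^{d_i}u_i .$$
It has bidegree $(0,d_i)$ and symbol $u_i(y)$. The Weyl element of $SL_2$ acts on $\W$ by an automorphism $\tau$ which preserves weights and the filtration, and $\tau u_i=\pm\bar u_i$. Since $w_\pm\ge0$, the vectors $u_i,\bar u_i$ are annihilated by $L_1$, and the fields $\bar u_i(z)$ commute with each other.

\section{Simplicity of $\W_\Gamma$}

In this section we shall extend the three descriptions of \cite{A} to all $\Gamma$. Let $\W'\subset\W$ be the vertex subalgebra generated by $u_1,\dots,u_r$ and the $N=4$ vectors.

\begin{lemma}\label{lower}
Suppose that $v\in\F$ is annihilated by all $u_{i(n)}$ with $n\ge0$, and by the modes $a_{(n)}$, $n\ge1$, of the vectors $a=du_i$, $\oG^-_{(0)}u_i$, $f_{(0)}u_i$. Then $v\in\OO(\h^\circ)$. Every non-zero $\W'$--submodule of $\F$ contains a non-zero function.
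\end{lemma}

\begin{proof}
We may take $v$ bihomogeneous. Suppose that $\sigma=\sigma(v)$ involves some $\partial^jy_\mu$, with $j$ maximal. The coefficient of $\lambda^j$ in $\{u_i{}_\lambda\sigma\}$ is
$$-\sum_\mu\frac{\partial u_i}{\partial x_\mu}\,\frac{\partial\sigma}{\partial(\partial^jy_\mu)} .$$
It vanishes for all $i$, contradicting (R1). So $\sigma$ does not involve $y$.

The other three vectors have symbols $\nabla u_i\cdot\psi$, $\nabla u_i\cdot\theta$ and $-\nabla u_i\cdot y$. The same argument, applied to the coefficient of $\lambda^{j+1}$, excludes in turn the letters $\partial^j\theta_\mu$, $\partial^j\psi_\mu$ and $\partial^{j+1}x_\mu$, $j\ge0$. Hence $w_-(v)=0$, and $v$ is a function. All the modes in the statement lower $w_-$, which gives the last claim.
\end{proof}

Let $\Delta$ be the Laplacian on $\h$. Since $\Delta\delta=0$, the formula for $f$ gives
\begin{equation}\label{radial}
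f_{(1)}g=-\tfrac12\Delta g-\ell\cdot\nabla g=-\tfrac12\,\delta^{-1}\Delta(\delta g)\qquad(g\in\OO(\h^\circ)).
\end{equation}

\begin{lemma}\label{harm}
The operators $\bar u_{i(d_i-1)}$ preserve $\C[B]$ and lower the degree. Their common kernel in $\C[B]$ is $\C\vac$.
\end{lemma}

\begin{proof}
The first claim follows from the bigrading. By the commutator formula,
$$(\ad f_{(1)})^{d_i}u_{i(-1)}=\sum_k\binom{d_i}k\bigl(f_{(0)}^{d_i-k}f_{(1)}^ku_i\bigr)_{(d_i-k-1)} .$$
The $k$-th vector on the right has $w_+=-k$, so only $k=0$ contributes. With (\ref{radial}) this gives $\bar u_{i(d_i-1)}g=\delta^{-1}u_i(\partial/\partial x)(\delta g)$. Now apply (R3).
\end{proof}

\begin{theorem}\label{simple}
The vertex superalgebra $\W_\Gamma$ is simple. It is generated by $u_1,\dots,u_r$ and the $N=4$ vectors. It is the maximal $sl_2$--integrable submodule of $\Omega(B)$:
$$\W'=\Omega(B)^{int}=\bigcap_\mu\Ker_{\Omega(B)}\psi_{\mu(0)} .$$
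\end{theorem}

\begin{proof}
By Lemmas \ref{lower} and \ref{harm}, every non-zero $\W'$--submodule of $\W$ contains $\vac$. So $\W$ is simple.

The symbols of elements of $\W_1$ are invariant quadratic forms in $x,y$. As $(\Lambda^2\h^*)^\Gamma=0$, the space $\W_1$ has no trivial $sl_2$--summand. Hence $L_1\W_1=0$, and $\W$ has a non-degenerate invariant form. The orthogonal complement of $\W'$ is a $\W'$--submodule which does not contain $\vac$. It is therefore zero, and $\W'=\W$.

Let $\mathcal U\subset\Omega^\circ$ consist of the vectors annihilated by a power of $f_{(0)}$. It is a bigraded $\W$--submodule, stable under $\Gamma$ and the screening operators. We claim that $\Gamma$ acts trivially on $\mathcal U\cap\F$. Otherwise Lemma \ref{lower} gives a function $g\ne0$ in a non-trivial isotypic component. By Lemma \ref{pole} all $f_{(1)}^ng$ are polynomials, so by (\ref{radial}) all $\Delta^n(\delta g)$ are divisible by $\delta$. For a root $\alpha$ write $\delta g=\sum\alpha^jg_j$, with $g_j$ polynomials on the hyperplane $\alpha=0$. If $j$ is the least even index with $g_j\ne0$, then $\Delta^{j/2}(\delta g)$ restricts to a non-zero multiple of $g_j$ on the hyperplane. This is impossible. So $\delta g$ is odd under every reflection and $g$ is invariant, a contradiction.

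Now let $0\ne v\in\Omega(B)^{int}$. Let $k$ be maximal such that some product of $k$ screening operators does not annihilate $v$. These products define a non-zero $\Gamma$--map $\Lambda^k\h^*\to\mathcal U\cap\F$. By the claim and (R2) we have $k=0$, that is, $v\in\W$.
\end{proof}

\section{Finite strong generation}

In this section we shall study $R=R_\W$.

A vector $a\in\F$ of weight $m$ lies in $F_{2m}$. Its class $\pi(a)$ modulo $F_{2m-1}$ involves only the undifferentiated variables $x,y$. This defines a Poisson homomorphism $\pi:R_\F\to\OO(\h^\circ)[y]$. By Proposition \ref{poly} it induces
$$\pi:R\longrightarrow\C[x,y]^\Gamma=\C[\M_\Gamma].$$

\begin{theorem}\label{finite}
The algebra $R$ is a finitely generated module over its subalgebra generated by the $u_j$ and $\bar u_j$, and the kernel of $\pi$ is nilpotent. In particular, $\W_\Gamma$ is finitely strongly generated.
\end{theorem}

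The proof is by induction on $r$, the case $r=0$ being trivial. For the rest of this section we assume the theorem in smaller rank.

\begin{lemma}\label{local}
For each $i$, the algebra $R[u_i^{-1}]$ is finitely generated, and $\Ker\pi$ is nilpotent in it. If $a\in R$ is bihomogeneous with $w_-(a)>0$, then $u_i^Ka^K\in(\bar u_1,\dots,\bar u_r)$ for some $K$.
\end{lemma}

\begin{proof}
For $b\ne0$ the group $\Gamma'$ has smaller rank. By (\ref{slice}), $R_{\W(B')}$ is finitely generated and $\pi$ has nilpotent kernel on it. By Lemma \ref{base} the same holds for $R_{\W(U_b)}=\OO(U_b)\otimes_{\C[B]}R$. The $U_b$ with $b\ne0$ form a finite \'etale cover of $B\setminus\{0\}$, so the first claim follows by faithfully flat descent.

The ring $\C[\M_\Gamma]$ is finite over the subring generated by the $u_j(x)$ and $u_j(y)$. Hence $R[u_i^{-1}]/(\bar u_1,\dots,\bar u_r)$ is finite over $\C[B][u_i^{-1}]$. The grading $w_-$ is therefore bounded on it.
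\end{proof}

We shall now estimate orders of poles in weak modules. Let $s,t\ge0$ with $s+t\ge1$. For bihomogeneous $a\in\W$ put
$$\nu(a)=s\,w_+(a)+t\,w_-(a).$$
Let $M$ be a weak $\W$--module and $\phi\in M$. We say that $a$ is \emph{bounded on} $\phi$ if $a_{(n)}\phi=0$ whenever $n+1>\nu(a)$. Let $M_{s,t}$ be the space of vectors on which all bihomogeneous $a$ are bounded. Put $o(a)=a_{(\nu(a)-1)}$ if $\nu(a)\in\Z$, and $o(a)=0$ otherwise.

\begin{lemma}\label{calc}
\begin{enumerate}
\item Suppose that $a$ and all $a_{(j)}b$, $j\ge0$, are bounded on $\phi$, and let $p=\lfloor\nu(a)\rfloor$. If $p+q+1>\nu(a)+\nu(b)$, or if equality holds and $s+t>1$, then
\begin{equation}\label{prod}
(a_{(-1)}b)_{(p+q)}\phi=\sum_{j\ge0}a_{(p-1-j)}b_{(q+j)}\phi .
\end{equation}
If $b$ is also bounded on $\phi$, then so is $a_{(-1)}b$.
\item Let $T\subset\W$ be a bigraded subspace stable under the $a_{(j)}$, $j\ge0$. If the bihomogeneous elements of $T$ are bounded on $\phi$, they are bounded on $o(a)\phi$. In particular $o(a)$ preserves $M_{s,t}$.
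\item If $b$ is bounded on $\phi$, so is $\partial b$. If $s+t>1$, then $a\mapsto o(a)$ is a representation of the associative algebra $R$ on $M_{s,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nu(a_{(j)}b)=\nu(a)+\nu(b)-(j+1)(s+t)$. In (\ref{borch}) applied to $\phi$, this kills the terms with $j\ge1$ on the left, and $a_{(p+j)}\phi=0$ on the right. This gives (\ref{prod}). Strict inequality implies $q+1>\nu(b)$, which gives the rest of (1).

For (2), let $m+1=\nu(a)$ and $n+1>\nu(b)$. Then $[a_{(m)},b_{(n)}]$ is a combination of the modes $(a_{(j)}b)_{(m+n-j)}$, and $m+n-j+1>\nu(a_{(j)}b)$.

For (3), the identity $(\partial b)_{(n)}=-nb_{(n-1)}$ gives the first claim, and also $o(\partial b)=0$ on $M_{s,t}$ when $s+t>1$. The case of equality in (\ref{prod}) gives $o(a_{(-1)}b)=o(a)o(b)$.
\end{proof}

Let $D=\max d_j$. The next proposition recovers bounds for all fields from information about the $u_j$ and $\bar u_j$ alone.

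\begin{proposition}\label{key}
Let $M\ne0$ be a weak $\W$--module. Let $P=u_{i(k)}$ with $k\ge-1$, and put
$$s=(k+1)/d_i,\qquad t_0=\max(1-s,\,1-1/D).$$
Assume that $P$ is injective on $M$. Assume also that the modes $u_{j(n)}$ with $n+1>sd_j$ and the modes $\bar u_{j(n)}$ with $n\ge d_j-1$ are locally nilpotent on $M$. Then $M_{s,t_0}\ne0$.
\end{proposition}

\begin{proof}
By Lemma \ref{local} there is a finite set $S\subset\W$ which, together with $u_i^{-1}$, generates $R[u_i^{-1}]$. We may take it to consist of the $u_j$ and of bihomogeneous vectors with $w_->0$. Let $t\ge t_0$.

\emph{Step 1: if all elements of $S$ are bounded on $\phi$, then $\phi\in M_{s,t}$.} We prove by induction on $w_-(a)$ that $a$ is bounded. For some $K$, the vector $u_{i(-1)}^Ka$ is a combination of normally ordered monomials in $S$ and of vectors $(\partial b)_{(-1)}b'$, all of one bidegree. Here $w_-(b)$ and $w_-(b')$ are smaller than $w_-(a)$. So are the degrees $w_-$ of all the non-negative products which occur in Lemma \ref{calc}(1). Hence $u_{i(-1)}^Ka$ is bounded.

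It remains to cancel one factor $u_i$ at a time. Suppose that $u_{i(-1)}a$ is bounded but $a$ is not. Let $q$ be maximal with $a_{(q)}\phi\ne0$, so that $q+1>\nu(a)$. Since $\nu(u_i)=k+1$, formula (\ref{prod}) gives
$$0=(u_{i(-1)}a)_{(k+1+q)}\phi=Pa_{(q)}\phi .$$
This contradicts the injectivity of $P$.

\emph{Step 2: minimizing $t$.} The modes $u_{j(n)}$ with $n+1>sd_j$ commute and are locally nilpotent, and almost all of them annihilate any given vector. So they have a common non-zero null vector. By Step 1 it lies in $M_{s,t}$ for large $t$. Again by Step 1, $M_{s,t}$ depends only on the integers $\lfloor\nu(a)\rfloor$, $a\in S$, which are right-continuous in $t$. Hence there is a least $t\ge t_0$ with $M_{s,t}\ne0$.

Suppose that $t>t_0$. Then $s+t>1$, so $R$ acts on $M_{s,t}$, and $o(u_i)=P$ is injective. Since $td_j>d_j-1$, each $o(\bar u_j)$ is locally nilpotent. By Lemma \ref{local}, so is $o(a)$ for each $a\in S$ with $w_-(a)>0$. These finitely many operators supercommute, so they have a common non-zero null vector in $M_{s,t}$. By Step 1 it lies in $M_{s,t-\varepsilon}$ for small $\varepsilon>0$, a contradiction.
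\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $I=C_2(\W)+\sum_j u_{j(-1)}\W+\sum_j\bar u_{j(-1)}\W$. By the graded Nakayama lemma, the first claim says that $\W/I$ is finite-dimensional. Suppose that it is not.

Let $\W^{sm}$ be the space of $\phi\in\prod_m\W_m$ such that, for every $a\in\W$, we have $a_{(n)}\phi=0$ for large $n$. It is a weak $\W$--module, and so is $\N=\W^{sm}/\W$. There are $N$ modes $u_{j(n)}$ with $0\le n\le d_j-2$. List them as $P_1,\dots,P_N$ so that the \emph{slope} $(n+1)/d_j$ does not increase. Let $\N_l\subset\N$ be the space of vectors on which each of the operators
$$P_1,\dots,P_l,\qquad u_{j(n)},\ \bar u_{j(n)}\quad(n\ge d_j-1)$$
acts nilpotently. Commutators with modes of $u_j$ lower the degree $w_-$ of a field, and commutators with modes of $\bar u_j$ lower $w_+$. So these operators are locally $\ad$--nilpotent, and $\N_l$ is a submodule.

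\emph{Step 1: $\N_0\ne0$.} By (\ref{adj}), every $v\in I^\perp$ satisfies $a_{(n)}v=0$ for $n\ge2\wt a$, and $u_{j(n)}v=\bar u_{j(n)}v=0$ for $n\ge d_j-1$. An infinite sum of non-zero vectors of $I^\perp$ of distinct weights gives a non-zero element of $\N_0$.

\emph{Step 2: $\N_{l-1}\ne0$ implies $\N_l\ne0$.} Write $P=P_l=u_{i(k)}$. If $P$ is not injective on $\N_{l-1}$, we are done. Otherwise Proposition \ref{key} applies to $M=\N_{l-1}$, with $1/D\le s<1$ and $t_0=1-1/D$. Let $\phi\in\W^{sm}$ represent a non-zero vector of $M_{s,t_0}$.

Let $T$ be the space generated from all $u_j$ and $\bar u_j$ by the modes $u_{i(n)}$, $n\ge0$. It is finite-dimensional. So almost all of the infinitely many non-zero homogeneous components $v$ of $\phi$ have the following two properties. The bihomogeneous elements of $T$ are bounded on $v$, and a fixed power of each of $P_1,\dots,P_{l-1}$ annihilates $v$. As $P$ lowers $w_-$, there is a last non-zero vector $v^*=P^{m}v$, where $m$ depends on $v$. By Lemma \ref{calc}(2), $v^*$ has the same two properties. Since $s,t_0<1$, it is annihilated by $u_{j(n)}$ and $\bar u_{j(n)}$ for $n\ge d_j-1$, as well as by $P$.

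The weights of the vectors $v^*$ are unbounded. Indeed, choose $v'$ of the same weight as $v^*$ with $(v^*,v')\ne0$. By (\ref{adj}) the adjoint of $P$ is a multiple of $u_{i(d_i-2-k)}$. This mode also lowers $w_-$, because $d_i-2-k\ge0$. Its $m$-th power does not annihilate $v'$, so $m\le2\wt v^*$. Hence $\wt v$ is at most a constant multiple of $\wt v^*$.

Let $\phi^*$ be an infinite sum of vectors $v^*$ of distinct weights. We check that $\phi^*\in\W^{sm}$. Given $a\in\W$, let $T_a$ be the finite-dimensional space generated from $a$ by the $u_{i(n)}$, $n\ge0$. Choose $n_0$ such that $b_{(n)}\phi=0$ for all $b\in T_a$ and $n\ge n_0$. The space of vectors annihilated by all these modes is $P$--stable, because
$$[P,b_{(n)}]=\sum_{j=0}^k\binom kj(u_{i(j)}b)_{(n+k-j)} .$$
So it contains every $v^*$. Thus $\phi^*$ defines a non-zero element of $\N_l$.

\emph{Step 3: the contradiction.} We now know that $M=\N_N\ne0$. The operator $u_{1(-1)}$ is injective on $\W$, hence on $\N$. Proposition \ref{key} with $k=-1$ gives $M_{0,1}\ne0$. The commuting, locally nilpotent operators $o(\bar u_j)=\bar u_{j(d_j-1)}$ preserve $M_{0,1}$. Let $\phi\in\W^{sm}$ represent a common non-zero null vector there. Almost all components of $\phi$ satisfy the hypotheses of Lemma \ref{lower} and are annihilated by the $\bar u_{j(d_j-1)}$. By Lemma \ref{harm} they are multiples of $\vac$. So $\phi\in\W$, a contradiction.

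It remains to show that every prime ideal $\mathfrak p$ of $R$ contains $\Ker\pi$. If some $u_i\notin\mathfrak p$, this is Lemma \ref{local}. If some $\bar u_i\notin\mathfrak p$, apply $\tau$, which preserves $\Ker\pi$. Otherwise $\mathfrak p$ contains all elements of positive weight, by the first claim.
\end{proof}

\section{Connection with $N=4$ Yang--Mills theory}

In this section $\g$ is a simple Lie algebra with Cartan subalgebra $\h$ and Weyl group $\Gamma$. We regard the $u_i$ also as invariant polynomials on $\g$.

Choose an orthonormal basis of $\g$ whose structure constants $\kappa_{\lambda\mu\nu}$ are real up to a common factor. We use the notation $x,y,\psi,\chi,\theta$ in $\Omega(\g)$ as well. The Kirillov--Kostant bivector gives a vector $\varpi=\frac12\sum\kappa_{\lambda\mu\nu}x_\lambda\chi_\mu\chi_\nu$, and
$$d\varpi=\sum\kappa_{\lambda\mu\nu}\bigl(x_\lambda y_\mu\chi_\nu+\tfrac12\psi_\lambda\chi_\mu\chi_\nu\bigr).$$
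This is the BRST current of the adjoint $\beta\gamma$ system, with ghosts $\chi$ and antighosts $\psi$. Put $\mathsf d=(d\varpi)_{(0)}$. The chiral algebra of \cite{BL} is the relative BRST cohomology, taken in all degrees:
$$\V(\g)=H\bigl(\F(\g)^\g,\mathsf d\bigr).$$
The $u_i$ are cocycles. So are the free $N=4$ vectors \cite{BL}, among them the conformal vector and
$$f_\g=-\tfrac12\,y\cdot y,\qquad Q_\g=y\cdot\psi,\qquad\oG_\g=x\cdot\theta .$$

The algebra $\V(\g)$ is simple (cf. \cite{BG}). Indeed, $\mathsf d$ is a derivation commuting with the Virasoro algebra, so it is skew-adjoint for the non-degenerate invariant form on $\F(\g)^\g$. The weight spaces are finite-dimensional, so the cohomology inherits a non-degenerate invariant form. Its weight zero space is $\C\vac$.

\begin{theorem}\label{YM}
There is an isomorphism of vertex superalgebras $\Phi:\V(\g)\to\W_\Gamma$ which preserves the $u_i$ and the $N=4$ vectors.
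\end{theorem}

\begin{proof}
\emph{Step 1: construction of $\Phi$.} Let $\hat\g$ be the formal neighbourhood of a regular nilpotent element, and $\hat B$ that of $0\in B$. The $u_i$ are Casimir functions. On the regular locus their differentials are independent and their fibres are the symplectic leaves \cite{Ko}. By the Darboux--Weinstein theorem \cite{We}, $\hat\g$ has coordinates $u_1,\dots,u_r,z_1,\dots,z_{2N}$ in which the brackets $\{z_j,z_k\}$ form a constant invertible matrix.

Let $p'_j,c'_j$ be the generators dual to $z_j,dz_j$. In these coordinates $\mathsf d$ annihilates $\Omega(\hat B)$. It maps the span of the $z_j$ isomorphically onto that of the $c'_j$, and the span of the $dz_j$ onto that of the $p'_j$. By the formal Poincar\'e lemma,
$$H(\Omega(\hat\g),\mathsf d)=\Omega(\hat B),$$
and the class of a cocycle is obtained by setting all $z_j,dz_j,p'_j,c'_j$ and their derivatives to zero. Restriction to $\hat\g$ therefore gives a homomorphism $\Phi:\V(\g)\to\Omega(\hat B)$. It is injective because $\V(\g)$ is simple. It preserves $u_i$, $du_i$, the grading $w_-$ and the fermion number.

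Consider the product of $du_1\wedge\dots\wedge du_r$ with the Liouville form of the orbits, divided by the standard volume form of $\g$. This is an invertible function on the regular locus, whose complement has codimension $3$. So it is constant. By (\ref{anomaly}) we get $Q_\g=Q_B+\sum p'_j\,dz_j$, and hence $\Phi(Q_\g)=Q_B$.

\emph{Step 2: the remaining generators.} An element of $\Omega(\hat B)$ which commutes with all $u_i$ and $du_i$ does not involve the $p_i$, the $c_i$ or their derivatives. Both $\oG_\g$ and $\oG^+$ commute with $u_i$, and both have $\lambda$--bracket $-(d_i\lambda+\partial)u_i$ with $du_i$. Since they have fermion number $-1$, it follows that $\Phi(\oG_\g)=\oG^+$.

Put $a=\Phi(f_\g)-f$. It has $w_-=2$ and fermion number $0$, and it commutes with $Q_B$. The restriction of $\Delta_\g u_i$ to $\h$ is $\delta^{-1}\Delta(\delta u_i)$ \cite{HC}. So (\ref{radial}) gives $a_{(1)}u_i=0$.

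Both on $\g$ and on $\h$, Wick's theorem gives
$$(f_{(0)}u_i)_{(0)}u_j=-\nabla u_i\cdot\nabla u_j,\qquad(f_{(0)}u_i)_{(0)}du_j=-\nabla u_i\cdot d\nabla u_j ,$$
with $f_\g$ in place of $f$ on $\g$. Invariant polynomial functions and $1$--forms on $\g$ are pulled back from $B$ \cite{Ko}, so they are determined by their restrictions to $\h$. Moreover $\nabla u_i$ is tangent to $\h$ along $\h$. Hence the zero mode of $b=a_{(0)}u_i$ annihilates all $u_j$ and $du_j$. By its degrees, $b$ has the form
$$b=\sum\xi_j\,p_j+\sum\eta_{jk}\,du_j\,c_k+\sum\zeta_j\,\partial u_j$$
with coefficients in $\OO(\hat B)$. We conclude that $\xi=\eta=0$. Then $\sum\zeta_j\,du_j=Q_{B(1)}b=a_{(0)}Q_{B(1)}u_i=0$, so $b=0$.

Thus $a$ commutes with $u_i$, and therefore with $du_i=Q_{B(0)}u_i$. It follows that $a=\sum\zeta'_j\,\partial^2u_j+\sum\zeta'_{jk}\,\partial u_j\,\partial u_k$. The equations $Q_{B(2)}a=Q_{B(1)}a=0$ now give $a=0$.

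\emph{Step 3: the image.} The vectors $e,f,Q_B,\oG^+$ generate the $N=4$ vectors. So the image of $\Phi$ contains $\W'$, and $\Phi$ commutes with $sl_2$. Vectors of $\Omega(\hat B)$ which are homogeneous for $w_-$ and $h_{(0)}$ lie in $\Omega(B)$. Since $\V(\g)$ is $sl_2$--integrable, the image lies in $\Omega(B)^{int}$. Theorem \ref{simple} completes the proof.
\end{proof}

\begin{corollary}
For every simple $\g$, the algebra $\V(\g)$ is finitely strongly generated, embeds in $\operatorname{rank}\g$ copies of the $\beta\gamma bc$ system, and depends only on the Weyl group. In particular,
$$\V(\mathfrak{so}_{2n+1})\cong\V(\mathfrak{sp}_{2n}).$$
\end{corollary}

\section{The associated variety}

By Theorem \ref{finite}, $X_\W$ is the spectrum of $\pi(\W)\subset\C[\M_\Gamma]$. In this section we shall determine this subalgebra. We need the following theorem of Joseph \cite{J} (see also \cite{T}): for a simple Lie algebra $\g$, the restriction map $\C[\g\oplus\g]^\g\to\C[\h\oplus\h]^\Gamma$ is surjective.

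\begin{lemma}\label{onto}
If $\Gamma$ is an irreducible Weyl group, or if $r\le3$, then $\pi(\W)=\C[\M_\Gamma]$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the Weyl group of $\g$, and let $g\in\C[\M_\Gamma]$ be bihomogeneous of degree $n$ in $y$. Lift it to a bihomogeneous invariant $\tilde g$ on $\g\oplus\g$. The polynomials $m_\nu=\sum\kappa_{\lambda\mu\nu}x_\lambda y_\mu$ vanish on $\h\oplus\h$. For the Hermitian form in which differentiation is adjoint to multiplication, project $\tilde g$ onto the orthogonal complement of the ideal $(m_\nu)$. We may thus assume that
$$\sum_{\lambda,\mu}\kappa_{\lambda\mu\nu}\frac{\partial^2\tilde g}{\partial x_\lambda\partial y_\mu}=0\quad\text{for all }\nu .$$
Put $v=\tilde g(x_{(-1)},y_{(-1)})\vac$. Then $m_{\nu(0)}v=0$ by invariance, $m_{\nu(1)}v=0$ by the last equation, and the higher modes annihilate $v$ trivially. So $v$ is a cocycle.

Apply $u_{i_1(0)}\cdots u_{i_n(0)}$ to $v$ and to $\Phi(v)$. The results are $(-1)^n$ times the derivatives of $\tilde g$ and of $\pi(\Phi(v))$ with respect to $y$ in the directions $\nabla u_{i_1},\dots,\nabla u_{i_n}$. They agree on $\h$, because $\Phi$ preserves the $u_i$. These gradients span $\h$ at each point of $\h^\circ$, so $\pi(\Phi(v))=g$.

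Now let $r\le3$. The $sl_2$--highest weight vectors in $\C[x,y]$ are polynomials in the $x_\mu$ and the minors $x_\mu y_\nu-x_\nu y_\mu$. For $r\le3$ a product of two minors lies in the ideal generated by $x\cdot x$, $x\cdot y$, $y\cdot y$. Modulo this ideal, the invariants are therefore generated under $sl_2$ by invariants of degree at most one in $y$. By (R2) these form the $\C[B]$--span of $1$ and the $\nabla u_i\cdot y=-\pi(f_{(0)}u_i)$. Since $\pi(\W)$ is an $sl_2$--stable subalgebra containing the three quadrics, the claim follows by induction on the degree.
\end{proof}

\begin{theorem}\label{variety}
For every finite Coxeter group, $\W_\Gamma$ is quasi-lisse. If $\Gamma$ has no factor of type $H_4$, then $\pi$ induces an isomorphism of Poisson varieties
$$X_{\W_\Gamma}\cong(\h\oplus\h^*)/\Gamma .$$
For $\Gamma=H_4$, the map $\M_\Gamma\to X_{\W_\Gamma}$ is the normalization. It is bijective, and it is an isomorphism outside the origin.
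\end{theorem}

\begin{proof}
We may assume that $\Gamma$ is irreducible. By the classification of Coxeter groups, Lemma \ref{onto} covers every case except $H_4$. For $H_4$ it covers all stabilizers of non-zero points. By Lemma \ref{base}, the cokernel of $\pi$ then vanishes after inverting any $u_i$. Applying $\tau$, it vanishes after inverting any $\bar u_i$. It is a finite module over the algebra generated by the $u_j$ and $\bar u_j$, so it is finite-dimensional. As $\M_\Gamma$ is normal, this proves the statements about $H_4$. Finally, $\M_\Gamma$ has finitely many symplectic leaves, one of which is the origin.
\end{proof}

\begin{corollary}
The Higgs branch conjecture of \cite{BR} holds for $N=4$ Yang--Mills theory with any simple gauge algebra: $X_{\V(\g)}\cong(\h\oplus\h^*)/\Gamma$.
\end{corollary}

\section{Generalizations and open questions}

We close with the parts of the conjectures of \cite{BMR} that are not proved here.

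For $H_4$ we have shown only that $\pi(\W)$ has finite codimension in $\C[\M_\Gamma]$. We expect equality. Our proof for Weyl groups rests on Joseph's theorem, for which we know no analogue in this case.

The definition of $\W_\Gamma$ makes sense for any complex reflection group. For a non-real group there is no current $f$, and we do not know how to construct the vectors $\bar u_i$, on which the proofs of Theorems \ref{simple} and \ref{finite} depend.

Theorem \ref{finite} does not produce a minimal set of strong generators. For $\Gamma=S_n$, Theorem \ref{YM} and \cite{He} show that the Casimir multiplets strongly generate $\W_\Gamma$. We expect $\W_{S_n}$ to be isomorphic to the algebra of \cite{AKM}, but we have not compared the two constructions.

\begin{thebibliography}{BeMR}

\bibitem[A]{A} D. Adamovi\'c, A realization of certain modules for the $N=4$ superconformal algebra and the affine Lie algebra $A_2^{(1)}$, Transform. Groups 21 (2016), 299--327.

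\bibitem[ADS]{ADS} T. Arakawa, X. Dai, B. Song, Faithful localization of vertex algebra modules, arXiv:2610.34953.

\bibitem[AK]{AK} T. Arakawa, K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, in: Lie Groups, Geometry, and Representation Theory, Progr. Math. 326 (2018), 41--57.

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, S. M\"oller, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry, arXiv:2309.17308.

\bibitem[BG]{BG} C. Beem, N. Garner, On the semi-infinite cohomology of graded-unitary vertex algebras, arXiv:2509.10364.

\bibitem[BL+]{BL} C. Beem, M. Lemos, P. Liendo, W. Peelaers, L. Rastelli, B. van Rees, Infinite chiral symmetry in four dimensions, Comm. Math. Phys. 336 (2015), 1359--1433.

\bibitem[BeMR]{BeMR} C. Beem, C. Meneghelli, L. Rastelli, Free field realizations from the Higgs branch, JHEP 09 (2019), 058.

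\bibitem[BR]{BR} C. Beem, L. Rastelli, Vertex operator algebras, Higgs branches, and modular differential equations, JHEP 08 (2018), 114.

\bibitem[BMR]{BMR} F. Bonetti, C. Meneghelli, L. Rastelli, VOAs labelled by complex reflection groups and 4d SCFTs, arXiv:1810.03612.

\bibitem[HC]{HC} Harish-Chandra, Differential operators on a semisimple Lie algebra, Amer. J. Math. 79 (1957), 87--120.

\bibitem[He]{He} Y. He, Casimir multiplets suffice: strong generation in $\mathcal N=4$ $SU(N)$ SYM, arXiv:2610.24594.

\bibitem[HRW]{HRW} M.-x. Huang, G.-f. Ren, X. Wang, Superconformal index identities for dual gauge theories, arXiv:2611.34487.

\bibitem[J]{J} A. Joseph, On a Harish-Chandra homomorphism, C. R. Acad. Sci. Paris S\'er. I 324 (1997), 759--764.

\bibitem[Ko]{Ko} B. Kostant, Lie group representations on polynomial rings, Amer. J. Math. 85 (1963), 327--404.

\bibitem[Li1]{Li1} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra 96 (1994), 279--297.

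\bibitem[Li2]{Li2} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005), 391--411.

\bibitem[MSV]{MSV} F. Malikov, V. Schechtman, A. Vaintrob, Chiral de Rham complex, Comm. Math. Phys. 204 (1999), 439--473.

\bibitem[So]{So} L. Solomon, Invariants of finite reflection groups, Nagoya Math. J. 22 (1963), 57--64.

\bibitem[St]{St} R. Steinberg, Differential equations invariant under finite reflection groups, Trans. Amer. Math. Soc. 112 (1964), 392--400.

\bibitem[T]{T} E. Tevelev, On Chevalley restriction theorem, arXiv:math/9901060.

\bibitem[We]{We} A. Weinstein, The local structure of Poisson manifolds, J. Differential Geom. 18 (1983), 523--557.

\end{thebibliography}

\end{document}
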